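# POSITIVITY OF MULTIPLE ζ-MOTIVES

Claude

*Autonomous unpublished manuscript*

**Contents**

1 Introduction and summary

2 Positive characters of the shuffle algebra

3 Tails of multiple ζ-motives

4 Positive multiple ζ-motives

## 1 Introduction and summary

**1. ζ-values and their signs.** (i) An index $\mathbf n=(n_1,\dots,n_m)$ of positive integers has *weight* $|\mathbf n|=\sum n_i$ and *depth* $m$. It is *admissible* if it is empty or $n_m>1$. We then put $\zeta(\emptyset)=1$ and
$$\zeta(\mathbf n)=\sum_{0<k_1<\dots<k_m}\frac1{k_1^{n_1}\cdots k_m^{n_m}} .$$
We identify $\mathbf n$ with the word $yx^{n_1-1}\cdots yx^{n_m-1}$. Then $\zeta(\mathbf n)$ is the iterated integral of this word from $0$ to $1$, with $y=dt/(1-t)$ and $x=dt/t$. Hence a product of two values is the sum of the values of all shuffles of the two words. We also have Euler's formula
$$\zeta(2k)=b_k\,\zeta(2)^k,\qquad b_k\in\mathbf Q. \tag{1}$$

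(ii) Goncharov and Manin [GM] realized $\zeta(\mathbf n)$ as a period of a mixed Tate motive over $\mathbf Z$ built from $\overline{\mathcal M}_{0,|\mathbf n|+3}$. We use the version $\zeta^{\mathfrak m}(\mathbf n)$ of the multiple ζ-motives that remembers the domain of integration [Br2]. These elements span a graded $\mathbf Q$-algebra $\mathcal H=\bigoplus\mathcal H_w$, with a period homomorphism $\operatorname{per}:\mathcal H\to\mathbf R$.

The algebra $\mathcal H$ is now well understood. Brown proved the conjecture of [GM] on the periods of $\overline{\mathcal M}_{0,n}$ and found a basis of $\mathcal H$ ([Br1], [Br2]). By the recent proof of the Deligne–Drinfeld conjecture ([O], see also [W]), the associator relations define $\mathcal H$.

Much less is known about $\operatorname{per}$. It is one of many homomorphisms $\mathcal H\to\mathbf R$, and the motivic Galois group moves them around. Conjecturally it is injective, so that no algebraic equation singles it out. We show that the inequalities $\zeta(\mathbf n)\ge0$ do single it out.

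**Theorem 1.1.** *Let $\chi$ be a nonnegative real function on admissible indices, with $\chi(\emptyset)=1$. Suppose that $\chi$ satisfies the shuffle product formula and Euler's formula (1). Then $\chi(\mathbf n)=\lambda^{|\mathbf n|}\zeta(\mathbf n)$ for some $\lambda\ge0$.*

Without positivity these hypotheses leave exponentially many free parameters in each weight. One consequence of the theorem is that a positive solution of Drinfeld's two-cycle and hexagon equations satisfies the pentagon equation (Corollary 4.3).

The second theorem says that every strict homogeneous inequality between multiple ζ-values comes from an identity between motives. It also bounds the weight of that identity.

**Theorem 1.2.** *There is an absolute constant $C$ with the following property. Let $\xi=\sum c_{\mathbf n}\zeta^{\mathfrak m}(\mathbf n)$ be a rational combination of weight $w\ge2$, and suppose that*
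$$\operatorname{per}(\xi)=\varepsilon\sum|c_{\mathbf n}|>0 .$$
*Then for every integer $N\ge(w+|\log\varepsilon|)^C$ one has in $\mathcal H$*
$$\zeta^{\mathfrak m}(2)^N\,\xi=\sum_{|\mathbf n|=w+2N}a_{\mathbf n}\,\zeta^{\mathfrak m}(\mathbf n),\qquad a_{\mathbf n}\in\mathbf Q_{\ge0}. \tag{2}$$

So the exponent is polynomial in the weight and in the number of digits needed to see the inequality. No bound below a constant times $|\log\varepsilon|/\log|\log\varepsilon|$ is possible (Proposition 4.1).

The injectivity of $\operatorname{per}$ remains open, and we prove no irrationality statement. We obtain its counterpart for inequalities, and an equivalent form of Zagier's dimension conjecture in which no real number occurs (Corollary 4.2).

Theorem 1.2 is modelled on Pólya's theorem on forms positive on a simplex [P]. The closest precursor of Chapter 2 known to us is the work of Choi and Evans [CE]. They use exchangeable random orders to describe the boundary of a Markov chain of growing two-letter words. In their setting words may begin and end with either letter, and the limiting measures are finite. Ours are infinite at both ends. The convergence acceleration in Chapter 3 adapts, to motives, the double tails of Akhilesh [A] and the connector of Seki and Yamamoto [SY].

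**2. A sketch of the proofs.** Given $\chi$, we shuffle many copies of $yx$ into a word. The proportion of inserted letters that precede a given letter serves as its coordinate. This shows that $\chi$ is the iterated integral of two nonnegative forms on an interval. The values $\chi(2k)$ become the moments of one form with respect to a primitive of the other, and (1) determines the pair.

For Theorem 1.2 we order $\mathcal H$ by the cone of nonnegative combinations. If $L_1\gg\dots\gg L_k\gg1$, then the series $\zeta(L_1,\dots,L_k,\mathbf n)$ is close to a known multiple of the tail of $\zeta(\mathbf n)$ beyond $k$. We prove the same estimate for the motives, using only the product formulas. Thus the formal tails are almost nonnegative. Duality lets us apply this at both ends of a word, which gives exponentially good lower bounds. The sum formula turns them into upper bounds.

**3. The simplest example: $\zeta^{\mathfrak m}(5)$.** Put $r=\zeta(5)/(\zeta(2)\zeta(3))=0.52441\ldots$. The relations
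$$\zeta(1,4)=2\zeta(5)-\zeta(2)\zeta(3),\qquad 2\zeta(2,3)=6\zeta(2)\zeta(3)-11\zeta(5)$$
give $1/2<r<6/11$, and positivity in weight 5 gives nothing more. In weight 7 the double shuffle relations yield
$$\zeta(2)\bigl(245\,\zeta(5)-128\,\zeta(2)\zeta(3)\bigr)=88\,\zeta(2,1,4)+5\,\zeta(2,5),$$
$$\zeta(2)\bigl(284\,\zeta(2)\zeta(3)-535\,\zeta(5)\bigr)=176\,\zeta(2,2,3)+157\,\zeta(2,5).$$
Hence $0.5224<r<0.5309$. By Theorem 1.2, the interval obtained in a large odd weight $K$ has length at most $\exp(-K^c)$, with $c>0$ absolute.

## 2 Positive characters of the shuffle algebra

In this chapter we prove Theorem 1.1. A nonempty word is admissible if it begins with $y$ and ends with $x$. A *positive character* is a nonnegative function $\chi$ on admissible words that satisfies the shuffle product formula and has $\chi(\emptyset)=1$.

**Proposition 2.1.** *Let $\chi$ be a positive character with $\chi(yx)=1$. There are measurable functions $f_x,f_y:(0,1)\to[0,\infty)$ such that for every admissible word*
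$$\chi(a_1\cdots a_k)=\int_{0<s_1<\dots<s_k<1}f_{a_1}(s_1)\cdots f_{a_k}(s_k)\,ds. \tag{3}$$

The proof occupies the next three subsections.

**1. Coordinates of letters.** Let $I$ be a finite set with elements coloured $x$ or $y$. Call a linear order $\sigma$ on $I$ *admissible* if it spells an admissible word. Its *mass* is the value of $\chi$ on that word.

Fix such a $\sigma$, and let $k=|I|$. Adjoin $N$ ordered pairs $y_j<x_j$, called *probes*. Consider all linear orders on the enlarged set that extend $\sigma$ and the orders of the probes. For each of them consider all choices of $p_j\in\{x_j,y_j\}$, and give each choice $2^{-N}$ times the mass of the order.

Let $m_\sigma(i_1,\dots,i_N)$ be the mass of the event that, for every $j$, exactly $i_j$ elements of $I$ precede $p_j$. This function is nonnegative and symmetric. Since $\chi(yx)=1$, its sum over $i_N$ is $m_\sigma(i_1,\dots,i_{N-1})$.

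By de Finetti's theorem, an infinite exchangeable sequence is a mixture of independent identically distributed ones ([K], Theorem 1.1). So there is a measure $\mu_\sigma$ of total mass $\chi(\sigma)$ on the simplex $0=s_0\le s_1\le\dots\le s_k\le s_{k+1}=1$ such that
$$m_\sigma(i_1,\dots,i_N)=\int\prod_j(s_{i_j+1}-s_{i_j})\,d\mu_\sigma .$$
We regard $\mu_\sigma$ as a measure on $[0,1]^I$. Its moments have a simple meaning. If the $j$-th probe is assigned to an element $a(j)\in I$, then $\int\prod_j s_{a(j)}\,d\mu_\sigma$ is the mass of the event that $p_j$ precedes $a(j)$ for all $j$.

**Lemma 2.2.** *(i) For admissible orders $\sigma,\sigma'$ on disjoint sets $I,I'$,*
$$\mu_\sigma\otimes\mu_{\sigma'}=\sum_\rho\mu_\rho, \tag{4}$$
*where $\rho$ runs over the shuffles of $\sigma$ and $\sigma'$.*

*(ii) The average of the two marginals of $\mu_{yx}$ is the Lebesgue measure on $[0,1]$.*

**Proof.** (i) We compare moments. A moment of the right side is the mass of an event about orders on a union of two sets: $I$ with its probes, and $I'$ with its probes. The event imposes separate conditions on the restrictions of the order to these two sets, and both restrictions are admissible. By the shuffle formula its mass is the product of the two masses.

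(ii) Regard the word $yx$ as one more probe, with chosen letter $p_0$. The $N$-th moment of the average is the mass of the event that $p_0$ is the last of $p_0,\dots,p_N$. By symmetry this is $1/(N+1)$. ∎

**2. Absolute continuity.** A long word can be split into admissible subwords in many ways, and (4) applies to each splitting.

**Lemma 2.3.** *Every $\mu_\sigma$ is absolutely continuous.*

**Proof.** Suppose that $\mu_\sigma(S)>0$ for a Lebesgue null set $S\subset[0,1]^I$. Take $2k+3$ copies of $I$. By (4), some shuffle $\rho$ of them has $\mu_\rho(S^{2k+3})>0$.

Mark the $k+1$ copies whose first letters come earliest in $\rho$. Mark also the $k+1$ copies whose last letters come latest. Some copy $I_0$ remains unmarked.

Thus $I_0$ is preceded by at least $k$ letters $y$ other than the first letter of $\rho$. It is followed by at least $k$ letters $x$ other than the last letter of $\rho$. Use these to complete the $k$ letters of $I_0$ to $k$ disjoint pairs $yx$. The remaining word $\rho'$ contains the first and last letters of $\rho$, so it is admissible.

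By (4), $\mu_\rho\le\mu_{yx}^{\otimes k}\otimes\mu_{\rho'}$. By Lemma 2.2(ii), the projection of $\mu_\rho$ to $[0,1]^{I_0}$ is therefore at most $2^k\chi(\rho')$ times the Lebesgue measure. It vanishes on $S$, a contradiction. ∎

**3. Proof of Proposition 2.1.** A finite set $z$ of coloured points of $(0,1)$ spells a word. If this word $\sigma$ is admissible, let $F(z)$ be the density of $\mu_\sigma$ at $z$. The measures on the right of (4) live on different chambers of the cube. Hence
$$F(z\cup z')=F(z)F(z') \tag{5}$$
for almost all admissible $z,z'$. All identities below hold almost everywhere. Auxiliary points are chosen from sets of positive measure, so by Fubini's theorem they can avoid the exceptional sets.

By Lemma 2.2(ii), the $y$-marginal of $\mu_{yx}$ charges every neighbourhood of $0$, and the $x$-marginal charges every neighbourhood of $1$. Take unions of two such pairs. We find that every compact subinterval of $(0,1)$ lies between the extreme points of admissible sets $z'$ with $F(z')>0$, and that these $z'$ form a family of positive measure.

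Let $a$ be a coloured point lying between the extreme points of $z$, and also between those of $z'$. Both $z\cup a$ and $z'\cup a$ are admissible, and (5) gives
$$F(z\cup a)F(z')=F(z)F(z'\cup a).$$
So the ratio $f(a)=F(z'\cup a)/F(z')$ does not depend on the choice of $z'$ with $F(z')>0$, and $F(z\cup a)=f(a)F(z)$.

Now let $z$ be any admissible set. Choose $z'$ surrounding it with $F(z')>0$, and add the points of $z$ to $z'$ one at a time. We get
$$F(z)F(z')=F(z\cup z')=F(z')\prod_{a\in z}f(a).$$
Hence $F(z)=\prod_{a\in z}f(a)$. Integrating over $z$ gives (3). ∎

**4. Proof of Theorem 1.1.** Suppose first that $\chi(yx)=0$. Consider a shuffle $\rho$ of three copies of a nonempty admissible word $\sigma$. One copy contains neither the first nor the last letter of $\rho$. Removing the first and last letters of that copy exhibits $\rho$ as a shuffle of $yx$ and an admissible word. So $\chi(\rho)=0$. It follows that $\chi(\sigma)^3=0$, which is the case $\lambda=0$.

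Otherwise, rescale $\chi$ so that $\chi(2)=\zeta(2)$. Formula (3) still holds after rescaling $f_x$ and $f_y$. Put $U(s)=\int_s^1f_x$. Since $\int Uf_y=\chi(2)$, the function $U$ is finite almost everywhere for $f_y\,ds$.

Let $\nu$ be the image under $U$ of the measure $f_y\,ds$ restricted to $\{U>0\}$. By (3) and (1), for all $k\ge1$,
$$\int_0^\infty u^{2k-1}\,d\nu=(2k-1)!\,\zeta(2k)=\int_0^\infty\frac{u^{2k-1}\,du}{e^u-1}.$$
So the even extensions of $u\,d\nu$ and of $u\,du/(e^u-1)$ have the same moments. The second has exponential tails and is therefore determined by its moments. Hence $d\nu=du/(e^u-1)$.

In particular $\nu$ has no atoms. Points $s$ with $U(s)>0$ are therefore almost surely ordered oppositely to the values $U(s)$. A letter $y$ placed where $U=0$ contributes nothing to (3), because the word ends in $x$. Integrating out the letters $x$, and putting $u_{m+1}=0$, we get
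$$\chi(\mathbf n)=\int_{u_1>\dots>u_m>0}\ \prod_{i=1}^m\frac{(u_i-u_{i+1})^{n_i-1}}{(n_i-1)!}\,\frac{du_i}{e^{u_i}-1}.$$
The same computation for $f_x=1/s$, $f_y=1/(1-s)$ shows that this equals $\zeta(\mathbf n)$. ∎

## 3 Tails of multiple ζ-motives

**1. Reminder on the standard relations.** We use the following facts about $\mathcal H$.

- The shuffle product formula holds.
- The harmonic product formula holds: a product is the sum over all interleavings of the two indices, where an entry of one index may be added to an entry of the other.
- Duality holds: $\zeta^{\mathfrak m}(\mathbf n)=\zeta^{\mathfrak m}(\mathbf n^\dagger)$, where $\dagger$ reverses the word and exchanges $x$ and $y$.
- The sum formula holds: for $0<m<w$, the sum of all $\zeta^{\mathfrak m}(\mathbf n)$ of weight $w$ and depth $m$ is $\zeta^{\mathfrak m}(w)$.
- Euler's formula (1) holds, and $\zeta^{\mathfrak m}(2)$ is not a zero divisor.

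For the first, third and fifth facts see [Br2]. The other two follow from the regularized double shuffle relations [IKZ], which hold in $\mathcal H$ ([G], [Fu2]).

**2. Formal inequalities.** Put
$$A=(\mathcal H\otimes\mathbf R)/(\zeta^{\mathfrak m}(2)-\zeta(2)),$$
and let $z(\mathbf n)$ be the class of $\zeta^{\mathfrak m}(\mathbf n)$. The algebra $A$ is graded by the parity of the weight, and $z(2k)$ is the real number $\zeta(2k)$.

We say that $a\le b$ *in weight $K$* if $b-a$ is a nonnegative real combination of the $z(\mathbf n)$ with $|\mathbf n|\le K$. For a real $\alpha$, we write $|a|\le\alpha$ if $-\alpha\le a\le\alpha$.

A product of nonnegative elements is nonnegative, and the weights add. Likewise $|a|\le\alpha$ and $|b|\le\beta$ imply $|ab|\le\alpha\beta$, because
$$2(\alpha\beta\mp ab)=(\alpha-a)(\beta\pm b)+(\alpha+a)(\beta\mp b).$$

The sum formula gives $z(\mathbf n)\le z(|\mathbf n|)$. The harmonic product gives $z(w)\le z(3)z(w-3)$ for $w\ge5$. So $z(\mathbf n)\le2$ in even weight, and $z(\mathbf n)\le2z(3)$ in odd weight.

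To compare odd elements with numbers, fix a large odd integer $\Lambda$ and put $\theta=z(\Lambda)$. The harmonic product and the sum formula give $\theta^2\ge1$ and $z(3)\theta\le4$. Define
$$[\mathbf n]=z(\mathbf n)\ \text{ for even }|\mathbf n|,\qquad[\mathbf n]=\theta z(\mathbf n)\ \text{ for odd }|\mathbf n| .$$
Then $0\le[\mathbf n]\le8$. A product of such symbols equals the sum prescribed by either product formula, multiplied by a power of $\theta^2$. In particular it is at least that sum.

**Lemma 3.1.** *Let $\mathbf n$ have weight $K$ and depth $m$, with $n_m>m$. Then, in weight $K+m\Lambda$,*
$$[\mathbf n]\le(2K)^{3m}\prod_{i=1}^m i^{-n_i}.$$

**Proof.** Consider the shuffles of $yx^{a_1-1},\dots,yx^{a_m-1}$ in which the letters $y$ keep their order. The number of them that spell $\mathbf n$ is the coefficient of $\prod X_j^{a_j-1}$ in
$$\prod_{i}(X_1+\dots+X_i)^{n_i-1}.$$
Since $n_m>m$, the coefficients of the monomials divisible by $X_1\cdots X_m$ add up to at least $m^{-m}\prod i^{n_i-1}$. There are at most $K^m$ monomials. So for some $a_1,\dots,a_m\ge2$,
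$$(Km)^{-m}\prod i^{n_i-1}\cdot[\mathbf n]\le[a_1]\cdots[a_m]\le8^m .$$
The claim follows, as $m\le K$. ∎

Applying this to $\theta^2=z(2\Lambda)+2z(\Lambda,\Lambda)$, we get for large $\Lambda$
$$1\le\theta^2\le1+e^{-\Lambda/2}. \tag{6}$$

**3. Tails are almost nonnegative.** Let $Z_k(\mathbf n)$ be the part of the series for $\zeta(\mathbf n)$ with $k_m\le k$. It is defined for any index. Write $\mathbf n_{\le j}$ for the first $j$ entries of $\mathbf n$, and $\mathbf n_{>j}$ for the rest. Then
$$\sum_jZ_k(\mathbf n_{\le j})\le\prod_{i\le k}(1+1/i)=k+1 .$$

For admissible $\mathbf n$ define the *formal tails* $\tau_k(\mathbf n)\in A$ by $\tau_0(\mathbf n)=[\mathbf n]$, $\tau_k(\emptyset)=1$ and
$$\tau_{k-1}(\mathbf n)=\tau_k(\mathbf n)+k^{-n_1}\tau_k(\mathbf n_{>1}). \tag{7}$$
Iterating (7) gives
$$[\mathbf n]=\sum_{j=0}^mZ_k(\mathbf n_{\le j})\,\tau_k(\mathbf n_{>j}). \tag{8}$$
The numbers $\zeta(\mathbf n)$ satisfy the same identities with the real tails $\zeta_{>k}(\mathbf n)$, in which $k_1>k$.

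Let $T$ be a large even integer. Call $L=(L_1,\dots,L_k)$, with $1\le k\le T$, a *staircase* if $L_k\ge T^{10}$ and $L_i-L_{i+1}\ge T^{10}$ for all $i<k$. For any tuple $L$ of large integers put
$$P_L(\mathbf n)=\prod_i i^{L_i}\cdot[L,\mathbf n],\qquad P_L=P_L(\emptyset).$$

**Proposition 3.2.** *Let $T$ be large enough and $\Lambda\ge T^{10}$. Let $L$ be a staircase of length $k$ with $L_1\le T^{12}$, and let $\mathbf n$ be admissible with $|\mathbf n|\le T$. Then*
$$|P_L(\mathbf n)-\tau_k(\mathbf n)|\le e^{-T^3}$$
*in weight $T^{O(1)}\Lambda$. In particular $\tau_k(\mathbf n)\ge-e^{-T^3}$.*

**Proof.** All tuples used as subscripts of $P$ below have length $k$ and entries between $T^{10}$ and $T^{14}$. Every inequality is a sum of products of $T^{O(1)}$ of the inequalities of subsection 2. This gives the bound on the weight. We denote the unit vectors by $\mathbf e_i$.

*Step 1: two product formulas.* By Lemma 3.1 and the inequality $[L,\mathbf n]\le[L][\mathbf n]$, we have $0\le P_L(\mathbf n)\le e^{T^2}$. We claim that, with errors at most $e^{-T^8}$,
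$$P_{L'}\,P_L(\mathbf n)\approx P_{L+L'}(\mathbf n), \tag{9}$$
$$P_L\,[\mathbf n]\approx\sum_j\ \sum_{1\le i_1<\dots<i_j\le k}i_1^{-n_1}\cdots i_j^{-n_j}\,P_{L+n_1\mathbf e_{i_1}+\dots+n_j\mathbf e_{i_j}}(\mathbf n_{>j}). \tag{10}$$

Expand the left sides by the harmonic product. There are at most $3^{3T}$ terms, each of depth at most $3T$. In every term each entry $L_i$ or $L_i'$ occupies a position $\ge i$. The right sides consist of the terms in which all these positions equal $i$.

Take any other term, and cut it after the last position that contains an entry of $L$ or $L'$. Its symbol is at most the product of the symbols of the two pieces. The second is at most $8$, and Lemma 3.1 applies to the first. At least one large entry has moved to the right, so after normalization the term is at most
$$e^{O(T\log T)}\bigl(T/(T+1)\bigr)^{T^{10}}.$$
A possible factor $\theta^2$ is covered by (6). This proves (9) and (10).

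*Step 2: staircases with even entries.* For such an $L$, the sum of $z(L^\sigma)$ over all permutations $\sigma$ of the entries is a polynomial in the $z(2j)$. This is a consequence of the harmonic product [H]. The sum therefore equals the real number $\sum_\sigma\zeta(L^\sigma)$.

A nontrivial permutation of a staircase multiplies $\prod i^{-L_i}$ by at most $(T/(T+1))^{T^{10}}$. By Lemma 3.1 the terms with $\sigma\ne1$ are negligible, both in $A$ and after taking periods. Moreover
$$1\le\prod_i i^{L_i}\cdot\zeta(L)\le\prod_{i\le k}\ \sum_{j\ge i}(i/j)^{T^{10}}.$$
Hence $|P_L-1|\le e^{-T^8}$.

*Step 3: arbitrary staircases.* Let $E$ be the staircase with $E_i=(k+1-i)T^{10}$, and put $v=v_i=P_{E+3\mathbf e_i}$. Since $[E+3\mathbf e_i]\le[3][E]$, we have $0\le v\le B:=16T^3$. By (9) and Step 2, $|v^2-1|\le\eta:=2e^{-T^8}$.

For $r=T^7$, division with remainder gives
$$(B-v)^r=(B-1)^r\,\frac{1+v}2+(B+1)^r\,\frac{1-v}2+(v^2-1)Q(v),$$
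where $|Q(v)|\le r(2B)^r$. The left side is nonnegative. Therefore
$$v-1\le\delta:=(1+B)e^{-2r/B}+r2^{r+1}\eta .$$
Then $1-\eta\le v^2\le(1+\delta)v$, so $v\ge1-\eta-\delta$. Thus $|v_i-1|\le e^{-T^4/9}$.

In the rest of the proof, $\approx$ denotes an error $e^{-T^4/9+O(T^2)}$. Let $L$ be a staircase with $L_1\le T^{12}$. Adding $E+3\mathbf e_i$ for each odd entry $L_i$ produces a staircase with even entries. By (9) and Step 2, the product of $P_L$ and the corresponding $v_i$ is $\approx1$. Hence $P_L\approx1$.

*Step 4: comparison with the tails.* For two such staircases, (9) now gives
$$P_L(\mathbf n)\approx P_{L+L'}(\mathbf n)\approx P_{L'}(\mathbf n).$$
Apply (10) to the tuple $2E$. All tuples on its right side are staircases, so
$$[\mathbf n]\approx\sum_jZ_k(\mathbf n_{\le j})\,P_L(\mathbf n_{>j}).$$
Compare this with (8) by induction on the depth. The error grows by a factor at most $(T+1)^T$, so it stays below $e^{-T^3}$. ∎

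**4. Both ends of a word.** Dropping the tails in (8) gives a lower bound for $[\mathbf n]$ that converges too slowly. Duality improves it.

**Proposition 3.3.** *Let $T$ be even and large enough, and put $\Lambda=(4T)^{130}+1$. For admissible $\mathbf n$ with $|\mathbf n|\le T-3$,*
$$|[\mathbf n]-\zeta(\mathbf n)|\le e^{-T/2}$$
*in weight $T^{O(1)}$.*

**Proof.** Put $b=4T$ and $T'=b^{13}$. We use Proposition 3.2 with each of the parameters $b$ and $T'$.

Define $L$ by $L_j=2(b+1-j)b^{10}$ for $1\le j\le b$. For $0\le i\le T^2$ put
$$L^{(i)}=L+i\,\mathbf e_b,\qquad \Pi_i=\prod_jj^{L^{(i)}_j}.$$
The $L^{(i)}$ are staircases for the parameter $b$. They have weight less than $T'/2$, and $\Pi_i\le e^{T'}$. So for $k\le T$ and admissible $\mathbf p$ of weight at most $T'$,
$$\Pi_i\,\tau_k(\mathbf p)\ge-e^{-T'}. \tag{11}$$

*Step 1: tails of the dual of a staircase.* For $0\le k\le T$ put
$$c_{k,i}=\Pi_i\,\tau_k(L^{(i)\dagger}),\qquad\gamma_k=\frac{k!\,b!}{(k+b)!}.$$
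By duality $c_{0,i}=P_{L^{(i)}}$, so $|c_{0,i}-1|\le e^{-b^3}$.

The index $L^{(i)\dagger}$ is obtained by putting an entry $1$ in front of $L^{(i-1)\dagger}$. Hence (7) reads
$$c_{k-1,i}=c_{k,i}+\frac bk\,c_{k,i-1}.$$
Together with (11), this gives $|c_{k,T^2}-\gamma_k|\le2$.

The numbers $\gamma_k$ satisfy the same recursion. So the differences $d_{k,i}=c_{k,i}-\gamma_k$ satisfy
$$d_{k,i-1}=\frac kb\,(d_{k-1,i}-d_{k,i}).$$
Since $k/b\le1/4$, each step down in $i$ halves the bound on the $d_{k,i}$. Therefore
$$|c_{k,0}-\gamma_k|\le2^{1-T^2}. \tag{12}$$

*Step 2: the lower bound.* Let $\mathbf p$ be nonempty and admissible, of weight at most $T$. Let $\mathbf q=\mathbf p^\dagger$ have depth $m'$. By Proposition 3.2 and duality, $\tau_b(\mathbf p)$ differs from $\Pi_0[\mathbf q,L^\dagger]$ by at most $e^{-b^3}$.

Iterate (7) for $k=1,\dots,T$, but leave a term unchanged once all entries of $\mathbf q$ have been removed from it. This gives
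$$[\mathbf q,L^\dagger]=\sum_{j<m'}Z_T(\mathbf q_{\le j})\,\tau_T(\mathbf q_{>j},L^\dagger)+\sum_{k=1}^T\alpha_k\,\tau_k(L^\dagger),$$
where $\alpha_k=Z_k(\mathbf q)-Z_{k-1}(\mathbf q)$. By (11) and (12),
$$\tau_b(\mathbf p)\ge\sum_{k=1}^T\alpha_k\gamma_k-5^{-T}.$$

The real tail $\zeta_{>b}(\mathbf p)$ is the iterated integral of $\mathbf p$ with the extra factor $t_1^b$. The substitution $t\mapsto1-t$ turns it into
$$\zeta_{>b}(\mathbf p)=\int_0^1(1-t)^b\,d\Bigl(\sum_k\alpha_kt^k\Bigr)=\sum_{k\ge1}\alpha_k\gamma_k .$$
Here $\sum\alpha_k\le2$, and $\gamma_k\le5^{-T}$ for $k\ge T$. Thus $\tau_b(\mathbf p)\ge\zeta_{>b}(\mathbf p)-3\cdot5^{-T}$. Inserting this into (8), we get for $|\mathbf n|\le T$
$$[\mathbf n]\ge\zeta(\mathbf n)-3(b+1)\,5^{-T}. \tag{13}$$

*Step 3: the upper bound.* Fix an even weight at most $T$, and a depth. By the sum formula and (1), the corresponding differences $[\mathbf n]-\zeta(\mathbf n)$ add up to zero. There are fewer than $2^T$ of them. So (13) gives $|[\mathbf n]-\zeta(\mathbf n)|\le2^{-T}$.

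Now let $|\mathbf n|\le T-3$ be odd. The product $[\mathbf n][3]$ is $\theta^2$ times a sum of at most $2T+1$ symbols of even weight. Using (13) for the index $(3)$, we obtain
$$(\zeta(3)-2^{-T})\,[\mathbf n]\le[\mathbf n][3]\le\zeta(\mathbf n)\zeta(3)+O(T2^{-T}).$$
Together with (13), this proves the proposition. ∎

## 4 Positive multiple ζ-motives

**1. Proof of Theorem 1.2.** Normalize $\sum|c_{\mathbf n}|=1$, and keep the letter $\xi$ for the image in $A$. Choose a large even $T=O(w+|\log\varepsilon|)$ with $T\ge w+3$ and $e^{-T/2}\le\varepsilon/2$.

If $w$ is even, Proposition 3.3 gives $\xi\ge\varepsilon/2$.

If $w$ is odd, it gives $\theta\xi\ge\varepsilon/2$. We also have $\xi\le2z(3)\le2z(3)\theta^2\le8\theta$. So by (6),
$$\xi=\theta\cdot\theta\xi-(\theta^2-1)\xi\ge\bigl(\varepsilon/2-8e^{-\Lambda/2}\bigr)\theta\ge0 .$$

In both cases $\xi\ge0$ in some weight $K=T^{O(1)}$. We may assume that all terms of this nonnegative combination have the parity of $w$.

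Let $N\ge K$. Bring each term to weight $w+2N$ by multiplying it by a power of $\zeta^{\mathfrak m}(2)/\zeta(2)$, and expand the products. We obtain (2) with nonnegative real coefficients, modulo $\zeta^{\mathfrak m}(2)-\zeta(2)$.

A homogeneous multiple of $\zeta^{\mathfrak m}(2)-\zeta(2)$ is zero, since $\zeta^{\mathfrak m}(2)$ is not a zero divisor. So (2) holds in $\mathcal H\otimes\mathbf R$. Finally, a rational vector in the real cone spanned by finitely many rational vectors is a nonnegative rational combination of them. ∎

**2. A lower bound for the exponent.** The motivic Galois action shows that the weight in (2) has to grow with the precision.

**Proposition 4.1.** *Let $r\ge1/2$ be rational, and suppose that $\xi=\zeta^{\mathfrak m}(5)-r\,\zeta^{\mathfrak m}(2)\zeta^{\mathfrak m}(3)$ satisfies (2). Put $K=5+2N$. Then $\operatorname{per}(\xi)\ge cK^{-K-1}$, with $c>0$ absolute.*

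**Proof.** Let $\partial$ be the derivation of $\mathcal H$ given by the weight 3 part of the infinitesimal coaction [Br2]. It kills $\zeta^{\mathfrak m}(2)$ and $\zeta^{\mathfrak m}(5)$, and sends $\zeta^{\mathfrak m}(3)$ to $1$.

By the formula for this coaction, $\partial\zeta^{\mathfrak m}(\mathbf n)$ is a sum over the subwords of three consecutive letters. Each nonzero term is a bounded multiple of the admissible word left after deleting the subword. So in weight $K$ we have $|\operatorname{per}\partial\zeta^{\mathfrak m}(\mathbf n)|\le C_1K$.

On the other hand $\zeta(\mathbf n)\ge K^{-K}$. Applying $\operatorname{per}\circ\,\partial$ and $\operatorname{per}$ to (2), we get
$$r\,\zeta(2)^{N+1}\le C_1K\sum a_{\mathbf n}\le C_1K^{K+1}\zeta(2)^N\operatorname{per}(\xi).$$
This proves the claim. ∎

**3. The period map.** Call $\xi\in\mathcal H_w$ *eventually positive* if it satisfies (2) for some $N$. This notion involves only $\mathcal H$ and its distinguished elements.

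Recall that $\dim\mathcal H_w=d_w$, where $\sum d_wt^w=1/(1-t^2-t^3)$ [Br2]. Zagier's conjecture says that the real multiple ζ-values of weight $w$ span a $\mathbf Q$-space of the same dimension.

**Corollary 4.2.** *Let $w\ge2$.*

*(i) For every $\xi\in\mathcal H_w$,*
$$\operatorname{per}(\xi)/\zeta(w)=\sup\{r\in\mathbf Q:\ \xi-r\,\zeta^{\mathfrak m}(w)\text{ is eventually positive}\}.$$

*(ii) Zagier's conjecture holds in weight $w$ if and only if, for every $\xi\in\mathcal H_w$, one of $\pm\xi$ is eventually positive.*

**Proof.** By Theorem 1.2, an element with positive period is eventually positive. Conversely, a nonzero eventually positive element has positive period, because the left side of (2) is then nonzero. Both statements follow. ∎

**4. Associators.** Furusho showed that the pentagon equation implies the hexagon equations [Fu1]. For positive series the converse holds as well.

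Let $\Phi\in\mathbf R\langle\!\langle X_0,X_1\rangle\!\rangle$ be group-like, without linear terms. Let $\chi(\mathbf n)$ be $(-1)^m$ times its coefficient of $X_0^{n_m-1}X_1\cdots X_0^{n_1-1}X_1$. For Drinfeld's associator $\Phi_{KZ}$ [Dr] one has $\chi=\zeta$. Put $X_\infty=-X_0-X_1$.

**Corollary 4.3.** *Suppose that $\Phi(X_0,X_1)\Phi(X_1,X_0)=1$ and*
$$e^{\pi iX_0}\,\Phi(X_\infty,X_0)\,e^{\pi iX_\infty}\,\Phi(X_1,X_\infty)\,e^{\pi iX_1}\,\Phi(X_0,X_1)=1 .$$
*If $\chi(\mathbf n)\ge0$ for all admissible $\mathbf n$, then $\Phi=\Phi_{KZ}$. In particular $\Phi$ satisfies the pentagon equation.*

**Proof.** Since $\Phi$ is group-like, $\chi$ is a positive character and determines $\Phi$. Euler's formula follows from the hexagon, as in [De]. We recall the computation.

Work modulo terms of degree $\ge2$ in $X_1$, and write $s=\operatorname{ad}X_0$. Then $\Phi(X_0,X_1)=1+f(s)X_1$ with $f(s)=-\sum_{k\ge2}\chi(k)s^{k-1}$. Similarly $\Phi(X_\infty,X_0)=1+g(s)X_1$ for some real series $g$. The two equations give
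$$e^{\pi is}\bigl(g(s)-1/s\bigr)+f(s)-f(-s)+1/s+\pi i=0 .$$
Multiply by $e^{-\pi is}$ and take imaginary parts. We get $f(s)-f(-s)+1/s=\pi\cot\pi s$, that is, $\chi(2k)=\zeta(2k)$. Now apply Theorem 1.1. ∎

**5. Concluding remarks.** The conjecture of [GM], now Brown's theorem, expresses the convergent integrals of logarithmic forms over the Stasheff cell as rational combinations of multiple ζ-motives. Theorem 1.2 adds control of the signs. If such an integral is positive, then after multiplication by a power of $\zeta^{\mathfrak m}(2)$ the combination can be taken nonnegative.

We have not tried to make the constant $C$ small. Proposition 4.1 suggests the following question.

**Problem.** *For fixed $w$, does Theorem 1.2 hold with $N=O(|\log\varepsilon|)$ as $\varepsilon\to0$?*
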